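\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{rem}[subsection]{Remark}

\renewcommand{\qedsymbol}{$\diamondsuit$}
\newcommand{\C}{\mathbb C}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title{Shuffle algebras and the ideal of the diagonals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the ideal of the polynomials in $n$ points of $\C^d$ which vanish whenever two of the points coincide. Haiman proved that for $d=2$ it is generated by the alternating polynomials, and expected the same in every dimension. We show that this holds if and only if $d\leq 2$ or $n\leq 5$, and that in all cases the ideal is the integral closure of the one generated by the alternating polynomials. As applications, we prove that the polygraph theorem and the normality of the isospectral Hilbert scheme do not extend to dimension three, and that certain ideals of catalecticant minors are not radical.
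\end{abstract}
\maketitle

\section*{Introduction}

Our purpose is to decide when the ideal of the diagonals of $(\C^d)^n$ is generated by alternating polynomials, and to find what remains true when it is not.

Let $I_{ij}$ be the ideal of the locus where the $i$-th and the $j$-th points coincide. Put $I_n^{(m)}:=\bigcap_{i<j}I_{ij}^m$ and $I_n:=I_n^{(1)}$, and let $J_n\subseteq I_n$ be the ideal generated by the alternating polynomials. For $d=1$ both $I_n$ and $J_n$ are generated by the Vandermonde determinant. For $d=2$, M. Haiman proved in his work on the $n!$ conjecture that
\begin{equation}\label{haiman}
J_n^m=I_n^m=I_n^{(m)},\quad\text{for all } n,m\geq 1
\end{equation}
(see \cite[Section 3.8]{H1}). He deduced it from his polygraph theorem, and used it to prove that the blow-up of $J_n$, which is the isospectral Hilbert scheme, is normal. In \cite[Section 5.2]{H1} he expected the polygraph theorem to hold for every $d$, together with these consequences. The question of whether $I_n=J_n$ in higher dimension is also discussed in \cite{H2} and \cite[Chapter 18]{MS}.

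In every dimension, blowing up the products of two alternating polynomials on the symmetric power gives the principal component of the Hilbert scheme of points (see \cite{ES}). K. Lee showed in \cite{Le} that this component need not be Cohen--Macaulay, which disproved another conjecture of \cite{H1}. As far as we know, the equality $I_n=J_n$ has remained undecided for $d\geq 3$.

We prove that $I_n=J_n$ if and only if $d\leq 2$ or $n\leq 5$ (Theorem \ref{main}). In all the other cases $J_n^m\neq I_n^m$ for every $m\geq1$. On the positive side, $I_n$ is always the integral closure of $J_n$ (Theorem \ref{integral}). The second equality of \eqref{haiman} fails too: $I_n^2\neq I_n^{(2)}$ for $d\geq 5$ and $n\geq 10$ (Theorem \ref{symbolic}). We do not know whether $I_n^m=I_n^{(m)}$ for $d=3,4$.

The language of shuffle algebras comes from M. Ronco's paper \cite{Ro}, where a sum over all shuffles is split into its terms and each term is treated as an operation in its own right. Alternating polynomials only involve signed sums of shuffles, and the difference between $I_n$ and $J_n$ appears when the shuffles are kept apart. We use the constructions of \cite{Ro}, but not its structure theorems. The method is the following:
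\begin{enumerate}
\item We make $\bigoplus I_n$ and $\bigoplus J_n$ into shuffle algebras. Concatenation can be undone by deconcatenation, so a counterexample for one value of $n$ gives one for all larger values.
\item Restricting an element of $I_n$ to a configuration gives an element of the free shuffle algebra on one generator. Invariant theory turns this into an equation of integral dependence.
\item We multiply three different shuffles of the volume of a tetrahedron. The result is the polynomial $[1234]\,[1256]\,[3456]$ in six points of $\C^3$, which lies in $I_6$ and not in $J_6$.
\end{enumerate}

The two examples of the paper were suggested by known invariants. The one above is the symbolic form of Toeplitz's invariant of a net of quadrics (see \cite{To}). The one of Section 5 comes from the invariant of degree ten of cubic fourfolds which vanishes on sums of nine cubes (see \cite{IR} and \cite{Je}). Our proofs do not depend on these works.

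\medskip

The sections are arranged as follows. Section 1 fixes notation and states the classical results that we need. Section 2 constructs the shuffle algebras, and Section 3 proves the integral dependence. In Section 4 we determine the pairs $(n,d)$ for which $I_n=J_n$. Section 5 deals with symmetric polynomials and symbolic powers. The last section gives applications to the isospectral Hilbert scheme, to polygraphs and to secant varieties.

\section{Preliminaries}

The ground field is $\C$, and $[n]$ denotes the set $\{1,\dots ,n\}$.

\medskip
\noindent{\bf Configurations and alternants.} Fix $d\geq 1$, let $E:=\C^d$, and let $R$ be the ring of polynomial functions on $E$. We identify $B_n:=R^{\otimes n}$ with the ring of polynomial functions of a configuration $p=(p_1,\dots ,p_n)\in E^n$, graded by total degree. The group $S_n$ acts on it by permuting the points. For $f\in B_n$, let $\ord (f)$ be the lowest degree of a term of $f$, with $\ord(0)=\infty$. We denote by $x$ the first coordinate of $E$, and put $x_i:=x(p_i)$.

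The {\it diagonal} $D_{ij}\subset E^n$ is the subspace $p_i=p_j$. The ideals $I_{ij}$, $I_n$ and $I_n^{(m)}$ are those of the introduction, with $I_1=B_1$.

\begin{defn}
The {\it alternant} of $u_1,\dots ,u_n\in R$ is the polynomial
$$\Delta(u_1,\dots ,u_n):=\det \bigl(u_k(p_i)\bigr)_{1\leq i,k\leq n}\in B_n.$$
We denote by $A_n$ the linear span of the alternants, by $A_n^m$ the linear span of the products of $m$ alternants, and by $J_n$ the ideal generated by $A_n$.
\end{defn}

The space $A_n$ consists of all the alternating elements of $B_n$. The ideals $J_n\subseteq I_n$ are homogeneous, and they are stable under $S_n$ and under $GL(E)$.

Let $\delta(n,d)$ be the least possible sum of the degrees of $n$ different monomials in $d$ variables. Since $A_n$ is spanned by alternants of different monomials, $\ord(a)\geq\delta(n,d)$ for all $a\in A_n$. We need two values:
\begin{equation}\label{delta}
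\delta(6,3)=0+3\cdot 1+2\cdot 2=7,\qquad \delta(10,5)=0+5\cdot 1+4\cdot 2=13.
\end{equation}

For $S\subseteq[n]$, let $p_S$ be the sequence of the points $p_i$ with $i\in S$, in increasing order of indices. When $\vert S\vert=d+1$, the {\it bracket} $[S]$ is the determinant of the matrix whose columns are the vectors $(1,p_i)$, for $i\in S$. It is homogeneous of degree $d$, and it vanishes on $D_{ij}$ for $i,j\in S$.

\begin{rem}\label{coefficients}
An element $g\in B_n\otimes R$ is a polynomial $g(p;q)$ in a configuration $p$ and one more point $q$. By multilinearity, $\det\bigl(g_k(p;p_i)\bigr)_{i,k}$ belongs to $J_n$ for all $g_1,\dots ,g_n\in B_n\otimes R$.
\end{rem}

\begin{rem}\label{dimension}
Let $d'\leq d$. The ring $B_n$ for $\C^{d'}$ is contained in the ring $B_n$ for $\C^d$, and setting the last $d-d'$ coordinates of every point equal to zero is a retraction. Both maps are ring homomorphisms which respect the ideals $I_{ij}$ and the space $A_n$. So, for a polynomial involving only the first $d'$ coordinates, membership in $J_n^m$, in $I_n^m$ or in $I_n^{(m)}$ is the same in both dimensions.
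\end{rem}

\noindent{\bf Shuffles.} We identify an $(n,m)$-shuffle with the subset $S\subset[n+m]$ of the $n$ positions occupied by the first word. Its complement is denoted by $S^c$ and its sign by $\sgn(S)$. The following definition is due to Ronco (see \cite[Section 2]{Ro}).

\begin{defn}
A {\it shuffle algebra} is a graded vector space $C=\bigoplus_{n\geq 1}C_n$ with a linear map $\bullet_S:C_n\otimes C_m\rightarrow C_{n+m}$ for each $(n,m)$-shuffle $S$, such that
$$f\bullet_S(g\bullet_T h)=(f\bullet_{S'}g)\bullet_{T'}h$$
whenever both sides assign the same sets of positions to $f$, $g$ and $h$.
\end{defn}

The operation given by $S=[n]$ is the {\it concatenation}, denoted by $\bullet_0$. The free shuffle algebra on one generator of degree one is $\bigoplus_n\C[S_n]$. The tensor space $B:=\bigoplus_{n\geq1}B_n$ is a shuffle algebra, with
$$(f\bullet_S g)(p):=f(p_S)\,g(p_{S^c}).$$
Multiplication of polynomials is a homomorphism from the Hadamard product of $B$ with itself to $B$, that is:
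\begin{equation}\label{hadamard}
(f\bullet_Sg)(f'\bullet_Sg')=(ff')\bullet_S(gg').
\end{equation}

\noindent{\bf Invariant theory.} We use three classical facts. The first one may be found in \cite{We}, the second one in \cite{DEP}, and the third one in \cite[Chapter 1]{MFK}.

\begin{prop}\label{classical}
\begin{enumerate}
\item A polynomial of degree $mn$ in the entries of an $n\times r$ matrix, homogeneous and invariant under left multiplication by $SL_n$, is a linear combination of products of $m$ minors of size $n$.
\item In the ring of polynomials in the entries of a $d\times r$ matrix, a highest weight vector of weight $\mu$ for $GL_d$ is a linear combination of products of minors. Each of these minors uses an initial segment of the rows, and in each product the sizes of the minors are the column lengths of the partition $\mu$.
\item In a finite dimensional representation of $SL_n$, two disjoint closed invariant subvarieties are separated by an invariant polynomial.
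\end{enumerate}
\end{prop}

\section{The shuffle algebra of configurations}

The spaces $I:=\bigoplus I_n$ and $J:=\bigoplus J_n$ are not closed under the operations $\bullet_S$. We correct this with a resultant, as is done for the sum of all the shuffles in cohomological Hall algebras (see \cite{KS}).

\begin{defn}
For $f\in B_n$, $g\in B_m$ and an $(n,m)$-shuffle $S$, let
$$f\circ_Sg:=(f\bullet_Sg)\prod_{i\in S,\ j\in S^c}(x_j-x_i).$$
We write $\circ_0$ when $S=[n]$.
\end{defn}

\begin{prop}\label{subalgebra}
The space $B$, with the operations $\circ_S$, is a shuffle algebra. Both $I$ and $J$ are shuffle subalgebras of it.
\end{prop}

\begin{proof}
A triple product which assigns the sets $S_1,S_2,S_3$ to $f,g,h$ equals
$$f(p_{S_1})\,g(p_{S_2})\,h(p_{S_3})\prod_{k<l}\ \prod_{i\in S_k,\ j\in S_l}(x_j-x_i),$$
for both ways of placing the parentheses. So $B$ is a shuffle algebra.

Let $f\in I_n$ and $g\in I_m$. If $p_i=p_j$, then $f(p_S)$, $g(p_{S^c})$ or the resultant vanishes, according to whether $S$ contains two, none or one of the indices $i,j$. Hence $f\circ_Sg\in I_{n+m}$.

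For $J$ it suffices, by \eqref{hadamard}, to consider $f=\Delta(u_1,\dots ,u_n)$ and $g=\Delta(v_1,\dots ,v_m)$. Let $h(p;q):=\prod_{i\in S}(x(q)-x_i)$, and apply Remark \ref{coefficients} to
$$u_1,\dots ,u_n,\ hv_1,\dots ,hv_m.$$
The last $m$ of these functions vanish at $q=p_i$ for $i\in S$. So the determinant is block triangular up to the order of its rows, and it equals
$$\pm f(p_S)\,g(p_{S^c})\prod_{j\in S^c}h(p;p_j)=\pm f\circ_Sg.\qedhere$$
\end{proof}

From now on, $1$ denotes the constant function in $B_1=I_1=J_1$ whenever it is a factor of a shuffle product. The next result shows that concatenation with it can be cancelled.

\begin{lem}\label{cancel}
Let $f\in B_n$ be homogeneous, let $m\geq 1$, and put $\rho:=\prod_{i=1}^n(x_{n+1}-x_i)$. If $\rho^m(f\bullet_01)$ belongs to $J_{n+1}^m$, then $f\in J_n^m$. The same holds with $I$ in place of $J$.
\end{lem}

\begin{proof}
Choose $q\in E$ with $x(q)=1$. Let $\pi:B_{n+1}=B_n\otimes R\rightarrow B_n$ be the ring homomorphism which evaluates the last factor at $q$. Clearly $\pi(I_{n+1})\subseteq I_n$, and expanding an alternant along its last row gives $\pi(J_{n+1})\subseteq J_n$. So the hypothesis implies that $f\prod_{i=1}^n(1-x_i)^m$ lies in $J_n^m$, respectively in $I_n^m$. These ideals are homogeneous, and the component of lowest degree of this product is $f$.
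\end{proof}

\begin{lem}\label{vandermonde}
Let $n\geq2$ and $V_n:=\prod_{k<l}(x_l-x_k)$. For all $i<j$, we have
$$\frac{V_n}{x_j-x_i}\,I_n\subseteq J_n.$$
\end{lem}

\begin{proof}
By symmetry we may take $(i,j)=(1,2)$. The ideal $I_{12}$ contains $I_n$, and is generated by the differences $y(p_2)-y(p_1)$, where $y$ runs over the coordinates of $E$. We have
$$\frac{V_n}{x_2-x_1}\bigl(y(p_2)-y(p_1)\bigr)=\Delta(1,y)\circ_01\circ_0\dots\circ_01,$$
which lies in $J_n$ by Proposition \ref{subalgebra}.
\end{proof}

\section{Integral dependence}

Let $V:=\C^n$, with basis $e_1,\dots ,e_n$. The component $\C[S_n]$ of the free shuffle algebra is identified with the subspace $W_0$ of $W:=V^{\otimes n}$ spanned by the tensors $e_{\sigma(1)}\otimes\dots\otimes e_{\sigma(n)}$, for $\sigma\in S_n$.

A configuration $p$ defines a linear map $L_p:R\rightarrow V$, by $L_p(u):=\sum_iu(p_i)e_i$. For $f\in B_n$, we have
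\begin{equation}\label{restriction}
L_p^{\otimes n}(f)=\sum_{i_1,\dots ,i_n}f(p_{i_1},\dots ,p_{i_n})\,e_{i_1}\otimes\dots\otimes e_{i_n}.
\end{equation}
If $f\in I_n$, the terms with a repeated index vanish, and so $L_p^{\otimes n}(f)\in W_0$.

The following Lemma is a special case of a theorem of Luna (see \cite{Lu}). We include a proof by the method of Kempf and Ness (see \cite{KN}).

\begin{lem}\label{semistable}
Let $w\in W_0$. If all the homogeneous $SL(V)$-invariant polynomials of positive degree on $W$ vanish at $w$, then $w=0$.
\end{lem}

\begin{proof}
Give $W$ the Hermitian product for which the tensors $e_{i_1}\otimes\dots\otimes e_{i_n}$ are orthonormal. A diagonal matrix of trace zero annihilates $w$, and an elementary matrix $E_{ij}$ with $i\neq j$ sends $w$ to a vector orthogonal to $W_0$. So $\langle Xw,w\rangle=0$ for all $X\in\mathfrak{sl}(V)$.

Write $g\in SL(V)$ as $g=k\exp(X)$, with $k$ unitary and $X$ Hermitian of trace zero. The function $t\mapsto\Vert\exp(tX)w\Vert^2$ is a combination of real exponentials with nonnegative coefficients. It is therefore convex, and its derivative at $0$ is $2\langle Xw,w\rangle=0$. Hence $\Vert gw\Vert\geq\Vert w\Vert$.

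Suppose $w\neq0$. Then $0$ is not in the closure of the orbit of $w$, which is the same for the classical and the Zariski topologies. By Proposition \ref{classical}(3), some invariant polynomial takes different values at $0$ and at $w$. One of its homogeneous components of positive degree does not vanish at $w$.
\end{proof}

\begin{thm}\label{integral}
For every $n$ there exists an integer $N$ such that, in any dimension $d$, every $f\in I_n$ satisfies an equation
$$f^N+a_1f^{N-1}+\dots +a_N=0,\quad\text{with } a_m\in A_n^m.$$
In particular, $I_n$ is the integral closure of $J_n$.
\end{thm}

\begin{proof}
Let $C\subseteq\C[W_0]$ be the graded ring of restrictions to $W_0$ of the $SL(V)$-invariant polynomials on $W$. By Lemma \ref{semistable}, its homogeneous elements of positive degree generate an ideal of finite codimension in $\C[W_0]$. So $\C[W_0]$ is a finite $C$-module, by the graded Nakayama lemma.

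Let $\xi\in\C[W_0]$ be the coefficient of $e_1\otimes\dots\otimes e_n$. It is integral over $C$. Taking the homogeneous part of degree $N$ of a monic equation of degree $N$, we get an identity
\begin{equation}\label{xi}
\xi^N+P_1\xi^{N-1}+\dots+P_N=0\quad\text{on } W_0,
\end{equation}
where $P_m$ is an invariant polynomial on $W$, homogeneous of degree $m$.

Let $f\in I_n$. Choose a subspace $U\subset R$, with a finite basis $u_1,\dots ,u_r$, such that $f\in U^{\otimes n}$. The function $L\mapsto P_m(L^{\otimes n}(f))$ on $\operatorname{Hom}(U,V)$ is an $SL(V)$-invariant polynomial, homogeneous of degree $mn$. By Proposition \ref{classical}(1), it is a linear combination of products of $m$ minors of size $n$ of $L$. For $L=L_p\vert_U$, these minors are alternants of the $u_k$. Therefore the polynomial
$$a_m(p):=P_m\bigl(L_p^{\otimes n}(f)\bigr)$$
belongs to $A_n^m$. By \eqref{restriction}, the tensor $L_p^{\otimes n}(f)$ lies in $W_0$, and $\xi$ takes the value $f(p)$ on it. Evaluating \eqref{xi} at this tensor gives the equation.

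Thus $I_n$ is contained in the integral closure of $J_n$. The other inclusion holds because $I_n$ is a radical ideal which contains $J_n$.
\end{proof}

\begin{cor}\label{order}
Every $f\in I_n$ satisfies $\ord(f)\geq\delta(n,d)$.
\end{cor}

\begin{proof}
We have $\ord(a_m)\geq m\,\delta(n,d)$. If $\ord(f)<\delta(n,d)$, then $f^N$ has smaller order than every other term of the equation, which is impossible.
\end{proof}

\section{Generation by alternants}

\noindent{\bf At most five points.} We begin with an interpolation formula.

\begin{lem}\label{interpolation}
Let $b_1,\dots ,b_n\in B_n$ be such that $b_i=b_j$ on $D_{ij}$, for all $i<j$. There exists $g\in B_n\otimes R$ such that $g(p;p_i)=b_i(p)$, for all $i$.
\end{lem}

\begin{proof}
Let $S\subseteq[n]$ be nonempty, and choose $j\in S$. Let $b_S(p;q)$ be the value of $b_j$ at the configuration obtained from $p$ by replacing all the points indexed by $S$ with $q$. By hypothesis, it does not depend on $j$. Define
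$$g:=\sum_{S\neq\emptyset}(-1)^{\vert S\vert+1}b_S.$$
If $S$ is nonempty and $i\notin S$, then $b_S(p;p_i)=b_{S\cup\{i\}}(p;p_i)$. So all the terms of $g(p;p_i)$ cancel in pairs, except $b_{\{i\}}(p;p_i)=b_i(p)$.
\end{proof}

\begin{prop}\label{brackets}
Suppose that $n=d+1$ or $n=d+2$. If $f\in I_n$ lies in the ideal generated by the brackets, then $f\in J_n$.
\end{prop}

\begin{proof}
For $n=d+1$ the only bracket is an alternant.

Let $n=d+2$, and let $c_i$ be $(-1)^{n-i}$ times the bracket which omits the index $i$. For $g\in B_n\otimes R$, apply Remark \ref{coefficients} to the constant function, the $d$ coordinates and $g$. Expanding along the last column, we get that
\begin{equation}\label{cramer}
\sum_{i=1}^n g(p;p_i)\,c_i\in J_n.
\end{equation}
For $g=1$ the determinant has two equal columns, so $\sum_ic_i=0$.

Write $f=\sum_ib_ic_i$, with $b_i\in B_n$. On $D_{ij}$ we have $c_k=0$ for $k\neq i,j$. Hence $c_j=-c_i$ and $0=f=(b_i-b_j)c_i$ on $D_{ij}$. But $c_i$ does not vanish identically on $D_{ij}$, since the $d+1$ points different from $p_i$ may be chosen freely. So $b_i=b_j$ on $D_{ij}$, and the result follows from Lemma \ref{interpolation} and \eqref{cramer}.
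\end{proof}

\begin{prop}\label{five}
If $n\leq 5$, then $I_n=J_n$ in every dimension.
\end{prop}

\begin{proof}
We may suppose that $n\geq 2$ and $d\geq3$. Let $Y$ be the $d\times(n-1)$ matrix with columns $p_i-p_n$, and let $B'\subset B_n$ be the ring of polynomials in its entries. In the coordinates $(Y,p_n)$ the diagonals are defined by conditions on $Y$ alone, so $I_n$ is generated by $I':=I_n\cap B'$.

Both $I'$ and $J_n$ are stable under $GL(E)$. By complete reducibility, it suffices to prove that every highest weight vector $f$ of $I'$ lies in $J_n$. Let $\ell\leq n-1$ be the number of nonzero parts of its weight. By Proposition \ref{classical}(2), the polynomial $f$ involves only the first $\ell$ rows of $Y$, and it lies in the ideal generated by the minors of size $\ell$ of these rows. Up to sign, these minors are brackets for the space $\C^\ell$.

If $\ell\leq2$, then $f\in J_n$ by Haiman's theorem \eqref{haiman} and Remark \ref{dimension}. If $\ell\geq3$, then $n\leq 5$ forces $n=\ell+1$ or $n=\ell+2$. In this case $f\in J_n$ by Proposition \ref{brackets}, applied in dimension $\ell$, and Remark \ref{dimension}.
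\end{proof}

\noindent{\bf Six points or more.} The first case which escapes the previous proof is $n=6$ and $\ell=3$. Let $x,y,z$ be the coordinates of $\C^3$, and let $v:=\Delta(1,x,y,z)\in B_4$. For $S\subset\{1,\dots,6\}$ with four elements, the bracket $[S]$ is the single shuffle $v\bullet_S(1\bullet_01)$. Define
$$f_6:=[1234]\,[1256]\,[3456],\qquad a_6:=\Delta(1,x,y,z,x^2,y^2).$$
These polynomials are nonzero and homogeneous, of degrees $9$ and $7$.

\begin{prop}\label{six}
For $d=3$, we have $f_6\in I_6$, and $f_6\,a_6^{m-1}\notin J_6^m$ for all $m\geq1$.
\end{prop}

\begin{proof}
Any two indices occur together in one of the three brackets, so $f_6\in I_6$.

Let $H\subset S_6$ be the group generated by the transpositions $(12)$, $(34)$ and $(56)$. Each of them changes the sign of two brackets and fixes the third one. So $f_6$ is invariant under $H$, and $H$ acts on $g:=f_6a_6^{m-1}$ by the character $\sgn^{m-1}$.

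Suppose that $g=\sum_kb_kQ_k$, with $b_k\in B_6$ and $Q_k\in A_6^m$. The group $H$ acts on each $Q_k$ by $\sgn^m$. Applying the operator $\frac18\sum_{\tau\in H}\sgn(\tau)^{m-1}\tau$, we obtain
$$g=\sum_kb'_kQ_k,\quad\text{where } b'_k:=\frac18\sum_{\tau\in H}\sgn(\tau)\,\tau(b_k).$$
Each $b'_k$ changes sign under each of the three transpositions. Write it in the coordinates of the vectors $p_1\pm p_2$, $p_3\pm p_4$ and $p_5\pm p_6$. All its monomials have odd degree in each of $p_1-p_2$, $p_3-p_4$ and $p_5-p_6$, so $\ord(b'_k)\geq3$.

By \eqref{delta}, $\ord(Q_k)\geq7m$. Hence $\ord(g)\geq7m+3$. But $g$ is nonzero and homogeneous of degree $9+7(m-1)=7m+2$, a contradiction.
\end{proof}

For $n\geq6$, define recursively the homogeneous polynomials $f_{n+1}:=f_n\circ_01$ and $a_{n+1}:=a_n\circ_01$.

\begin{thm}\label{main}
The equality $I_n=J_n$ holds if and only if $d\leq2$ or $n\leq5$. For $d\geq3$ and $n\geq6$, we have $f_n\in I_n$, $a_n\in J_n$ and
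$$f_n\,a_n^{m-1}\in I_n^m\setminus J_n^m,\quad\text{for all } m\geq1.$$
\end{thm}

\begin{proof}
The equality is known for $d\leq2$, and for $n\leq5$ it is Proposition \ref{five}.

For the other cases we may take $d=3$, by Remark \ref{dimension}. Proposition \ref{subalgebra} gives $f_n\in I_n$ and $a_n\in J_n$, so $f_na_n^{m-1}\in I_n^m$. With the notation of Lemma \ref{cancel}, formula \eqref{hadamard} gives
$$f_{n+1}\,a_{n+1}^{m-1}=\rho^m\bigl((f_n\,a_n^{m-1})\bullet_01\bigr).$$
By that Lemma, $f_na_n^{m-1}\notin J_n^m$ follows from Proposition \ref{six} by induction on $n$.
\end{proof}

\section{Symmetric elements and symbolic powers}

The polynomial $f_6$ is not symmetric. We now construct a symmetric element of $I_{10}\setminus J_{10}$, for $d=5$. It expresses that the Gale transform of the ten points lies on a quadric of $\mathbb P^3$.

For a $4\times10$ matrix $G=(g_{ki})$, let $Q(G)$ be the determinant of the $10\times10$ matrix $(g_{ki}g_{li})$, with rows indexed by the pairs $k\leq l$ and columns indexed by $i$. It is alternating in the columns of $G$, and
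$$Q(hG)=\det(h)^5\,Q(G),\quad\text{for } h\in GL_4.$$
By Proposition \ref{classical}(1), there exists a homogeneous polynomial $P$ of degree $5$ such that $Q(G)=P\bigl((\det G_S)_S\bigr)$. Here $S$ runs over the $(4,6)$-shuffles, and $G_S$ is formed by the columns indexed by $S$. Define
$$F:=P\bigl((\sgn(S)\,[S^c])_S\bigr)\in B_{10}.$$

\begin{prop}\label{ten}
The polynomial $F$ is nonzero, symmetric and homogeneous of degree $25$. It belongs to $I_{10}^{(2)}$.
\end{prop}

\begin{proof}
The brackets have degree $5$, so $F$ is homogeneous of degree $25$.

Let $M$ be the $6\times10$ matrix with columns $(1,p_i)$, and suppose that it has rank $6$. Let $G$ be a matrix whose rows are a basis of the kernel of $M$. As functions of the rows of a $4\times10$ matrix $Z$, both sides of
\begin{equation}\label{gale}
\det\begin{pmatrix}Z\\M\end{pmatrix}=\det(ZG^t)
\end{equation}
are nonzero alternating forms on the quotient of $\C^{10}$ by the row space of $M$, which has dimension $4$. So \eqref{gale} holds after rescaling one row of $G$. Taking coordinate vectors as rows of $Z$, we get $\det G_S=\sgn(S)[S^c]$. Hence $F(p)=Q(G)$ for any basis $G$ which satisfies \eqref{gale}.

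Exchange two points. To preserve \eqref{gale}, we exchange the corresponding columns of $G$ and change the sign of one of its rows. This multiplies $Q(G)$ by $(-1)(-1)^5=1$. So $F$ is symmetric.

Suppose that $p_i=p_j$ and that $M$ has rank $6$. We may take $e_i-e_j$ as the first row of $G$. Then the four rows $(g_{1s}g_{ls})_{s}$, for $1\leq l\leq4$, are supported on the two columns $i$ and $j$, so $Q(G)=0$. These configurations are dense in $D_{ij}$, hence $F\in I_{ij}$. Since $F$ is symmetric, it is even in $p_i-p_j$ when written in terms of $p_i\pm p_j$. Therefore $F\in I_{ij}^2$.

Finally, let $\varepsilon_1,\dots,\varepsilon_4$ be the basis of $\C^4$. Let $G_0$ be the matrix whose columns are the six vectors $\varepsilon_k+\varepsilon_l$, for $k<l$, and the four vectors $-3\varepsilon_k$. Their squares are a basis of $\operatorname{Sym}^2\C^4$, so $Q(G_0)\neq0$. Their sum is zero, so the kernel of $G_0$ has a basis of six vectors which begins with $(1,\dots ,1)$. These vectors are the rows of the matrix $M$ of a configuration $p$, and $F(p)$ is a nonzero multiple of $Q(G_0)$.
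\end{proof}

\begin{thm}\label{symbolic}
Let $d\geq5$.

\noindent{\bf a)} The symmetric polynomial $F\in I_{10}$ does not belong to $J_{10}$.

\noindent{\bf b)} For all $n\geq10$, we have $I_n^2\neq I_n^{(2)}$.
\end{thm}

\begin{proof}
By Remark \ref{dimension}, we may take $d=5$.

\noindent{\bf a)} Suppose that $F=\sum_kb_kQ_k$, with $Q_k\in A_{10}$. Averaging over $S_{10}$ replaces each $b_k$ by its alternating part, so $F\in A_{10}^2$. By \eqref{delta} this gives $\ord(F)\geq26$, against Proposition \ref{ten}.

\noindent{\bf b)} By Corollary \ref{order} and \eqref{delta}, every element of $I_{10}^2$ has order at least $26$. So $F\in I_{10}^{(2)}\setminus I_{10}^2$. If $g\in I_n^{(2)}\setminus I_n^2$ is homogeneous, then $\rho^2(g\bullet_01)$ is a homogeneous element of $I_{n+1}^{(2)}$. It is not in $I_{n+1}^2$, by Lemma \ref{cancel}.
\end{proof}

\section{Applications}

\noindent{\bf I. The isospectral Hilbert scheme.} Let $X_n(\C^d)$ be the blow-up of $E^n$ along $J_n$. It is the principal component of the isospectral Hilbert scheme (see \cite[Sections 3.4 and 5.2]{H1}), and it is normal for $d=2$.

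\begin{cor}
For $d\geq3$ and $n\geq6$, the variety $X_n(\C^d)$ is not normal.
\end{cor}

\begin{proof}
Let $f:=f_n$ and $a:=a_n$ be as in Theorem \ref{main}. The ring $C:=\bigcup_{m\geq1}a^{-m}J_n^m$ is the coordinate ring of an affine open subset of the blow-up. Dividing the equation of Theorem \ref{integral} by $a^N$, we see that $f/a$ is integral over $C$. If it belonged to $C$, then $fa^{m-1}$ would lie in $J_n^m$ for some $m$, against Theorem \ref{main}.
\end{proof}

\noindent{\bf II. Polygraphs.} For a map $\varphi:[l]\rightarrow[n]$, let $Z_\varphi\subset E^n\times E^l$ be the set of pairs $(p,q)$ such that $q_k=p_{\varphi(k)}$ for all $k$. The {\it polygraph} $Z(n,l)$ is the union of the subspaces $Z_\varphi$. Let $R(n,l)$ be its reduced coordinate ring. Haiman's polygraph theorem states that, for $d=2$, this ring is a free module over $\C[x_1,\dots ,x_n]$.

\begin{cor}
For $d\geq3$ and $n\geq6$, neither $J_n$ nor $R(n,n)$ is a projective module over $\C[x_1,\dots ,x_n]$.
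\end{cor}

\begin{proof}
Let $K$ be the field of fractions of $\C[x_1,\dots ,x_n]$. Suppose that $J_n$ is a direct summand of a free module $L$. By Lemma \ref{vandermonde}, any $f\in I_n$ is an element of $K\otimes J_n\subseteq K\otimes L$. Moreover, the denominators of its coordinates in a basis of $L$ divide all the polynomials $V_n/(x_j-x_i)$. These polynomials have no common factor, so $f\in L\cap(K\otimes J_n)=J_n$. This contradicts Theorem \ref{main}.

It remains to see that $J_n$ is a direct summand of $R(n,n)$, for which we follow \cite[Section 3.8]{H1}. The group $S_n$ acts $B_n$-linearly on $R(n,n)$ by permuting the points $q_k$. The alternating part for this action is a direct summand, generated over $B_n$ by the alternants in $q$. So restriction to the subspace $q=p$ maps it onto $J_n$.

An alternating element vanishes on $Z_\varphi$ when $\varphi$ is not bijective, and the other subspaces $Z_\varphi$ are permuted transitively. Hence this restriction is also injective.
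\end{proof}

\noindent{\bf III. Catalecticant minors.} Let $R_{\leq e}$ be the space of polynomials of degree at most $e$ on $E$. The cone $\sigma_r$ over the $r$-th secant variety of the $e$-th Veronese embedding of $\mathbb P^d$ is the closure, in the dual of $R_{\leq e}$, of the set of linear combinations of $r$ evaluations at points of $E$. The $i$-th {\it catalecticant matrix} of a linear form $\phi$ on $R_{\leq e}$ is $\bigl(\phi(uv)\bigr)$, where $u$ and $v$ run over the monomials of degrees at most $i$ and at most $e-i$, respectively.

W. Buczy\'nska and J. Buczy\'nski proved that for $r\leq10$, $e\geq2r$ and $r\leq i\leq e-r$, the minors of size $r+1$ of this matrix define $\sigma_r$ as a set (see \cite[Theorem 1.1]{BB}). We show that they need not generate its ideal, however large $e$ is. The passage from symmetric elements of $I_n$ to equations of $\sigma_{n-1}$ is the one given by prolongations (see \cite{SS}).

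\begin{cor}
Let $d\geq5$ and $e\geq5$. There exists a form of degree $10$ which vanishes on $\sigma_9$ and is not a linear combination of minors of size $10$ of catalecticant matrices. For $e\geq18$ and $9\leq i\leq e-9$, the ideal generated by the minors of size $10$ of the $i$-th catalecticant matrix is not radical.
\end{cor}

\begin{proof}
The symmetric tensors $g\in R_{\leq e}^{\otimes10}$ correspond bijectively to the forms of degree $10$ on the dual of $R_{\leq e}$, by $\Phi_g(\phi):=\phi^{\otimes10}(g)$.

A bracket has degree at most one in each point, so $F\in R_{\leq5}^{\otimes10}$. If $\phi$ is a linear combination of nine evaluations, then $\Phi_F(\phi)$ is a linear combination of values of $F$ at configurations with a repeated point. So $\Phi_F$ vanishes on $\sigma_9$.

On the other hand, expanding both alternants gives
$$\phi^{\otimes10}\bigl(\Delta(u_1,\dots ,u_{10})\,\Delta(v_1,\dots ,v_{10})\bigr)=10!\,\det\bigl(\phi(u_kv_l)\bigr)_{k,l}.$$
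Hence every linear combination of catalecticant minors of size $10$ is of the form $\Phi_g$ with $g\in A_{10}^2$. By Theorem \ref{symbolic}, the form $\Phi_F$ is not one of them. The second assertion follows from the first one and the result of \cite{BB} stated above.
\end{proof}

\end{document}
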